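\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Rr}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\vr}{\varrho}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}

\title[Localization of arbitrary Grad-Shafranov equilibria]{Localization of arbitrary Grad-Shafranov equilibria: a Runge theorem for compactly supported steady solutions of the three dimensional Euler equations, and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth solution of the Grad-Shafranov equation in a solid torus, with arbitrary swirl and pressure profiles, can be approximated in any $C^k$ norm by smooth steady solutions of the 3D Euler equations with compact support in $\Rr^3$. The approximation error cannot be removed in general. The same result holds for the 2D Boussinesq system, where it gives compactly supported steady states with nonzero temperature.
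\end{abstract}

\maketitle

\section{Introduction}

A steady motion of an ideal fluid filling space is a solution $u(x)\in\Rr^3$, $p(x)\in\Rr$ of the incompressible Euler equations
\begin{equation}\label{euler}
u\cdot\na u+\na p=0,\qquad \na\cdot u=0.
\end{equation}
With the magnetic field in the place of $u$, the same system governs magnetohydrostatic equilibria. The pressure solves $-\Delta p=\pa_i\pa_j(u_iu_j)$, so each part of the fluid acts on every other part. If $u$ has compact support, then $p$ is constant near infinity, and
\[
\int_{\Rr^3}u_iu_j\,\pa_i\pa_jh\,dx=0\qquad\text{for every harmonic function } h.
\]
These infinitely many identities suggest that compact support is a severe restriction. Indeed, a compactly supported solution vanishes if it is Beltrami (\cite{CC,Nad}), or if it is axisymmetric without swirl (\cite{JX}).

Gavrilov \cite{Gav} nevertheless found nonzero solutions in $C_0^\infty(\Rr^3)$. Constantin, La and Vicol \cite{CLV} derived them from the Grad-Shafranov equation for axisymmetric flows, supplemented by the \emph{localizability} condition $u\cdot\na p=0$. This condition allows one to multiply $u$ by a cutoff function of $p$, but it makes the problem overdetermined and leaves very few solutions (see also \cite{PS}). Dom\'inguez-V\'azquez, Enciso and Peralta-Salas \cite{DEP} dispensed with it for discontinuous, piecewise smooth flows. Recently Enciso and Fern\'andez \cite{EF} did so for smooth flows. Both works perturb a radial planar vortex which is bent into a thin ring. Much more flexibility is known for weak solutions of low regularity (\cite{CS,EPP}).

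These examples leave open the question of \emph{which} steady flows can be localized. The Grad-Shafranov equation contains two free functions and has many local solutions, among them the equilibria of Solov'ev \cite{Sol} and the smooth equilibria used to model tokamaks. It is pointed out in \cite{CLV} that such solutions are beyond the reach of the cutoff. We show that, up to an arbitrarily small error, all of them can be localized.

We write $\Pi=\{(r,z): r>0\}$ for the meridian half plane, and $\widehat E\subset\Rr^3$ for the set obtained by rotating $E\subset\Pi$ about the axis. A \emph{smooth disk} is a planar set diffeomorphic to the closed unit disk.

\begin{thm}\label{main}
Let $K\subset\Pi$ be a smooth disk. Let $u_0$ be the steady flow \eqref{ansatz} generated by a smooth solution $\psi_0$ of the Grad-Shafranov equation \eqref{gs} near $K$, with any smooth swirl $F$ and any smooth plasma pressure $P$. For every $k\ge0$ and $\eps>0$ there is a solution of \eqref{euler} with $u\in (C_0^\infty(\Rr^3))^3$ and $p\in C_0^\infty(\Rr^3)$ such that
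\[
\|u-u_0\|_{C^k(\widehat K)}<\eps .
\]
In $\widehat K$, the flow $u$ is generated by a solution of \eqref{gs} with the same $F$ and $P$.
\end{thm}

No smallness, thinness, nondegeneracy or boundary condition is assumed, and the streamlines of $u_0$ may enter and leave $\widehat K$. Thus compact support imposes no local restriction on a Grad-Shafranov flow that survives taking limits. In the magnetic reading, every such equilibrium is, up to $\eps$, the core of a smooth equilibrium in a medium of constant pressure, with no coils and no field outside a bounded set.

The precise result is Theorem \ref{precise}, in which the shape of the support is also prescribed. Theorem \ref{planar} extends the approximation to flows which are invariant under a translation. The error $\eps$ is necessary, and so is some assumption on the topology of $K$ (Remarks \ref{exact} and \ref{hole}). We do not treat sets that meet the axis, or flows without symmetry such as those of \cite{GLT,Lan}. Section \ref{bous} concerns the 2D Boussinesq system. There we show that localizable solutions with compact support have zero temperature (Proposition \ref{nogo}), while the analogue of Theorem \ref{main} holds (Theorem \ref{bousthm}).

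Several ingredients of the proof are known. The flow is brought to rest by a non-Lipschitz absorption term (\cite{BBC}). The use of such a term for smooth Euler flows, and the regularity argument in Lemma \ref{wall}, are due to \cite{EF}. Lemma \ref{runge} is a variant of the Lax-Malgrange approximation theorem (\cite{Lax,Mal}), which was applied to Beltrami fields in \cite{EP}. Thin vortex rings go back to \cite{Fra}, and with swirl to \cite{Tur,CWZ}; we construct them by a reduction of the type used in \cite{CLW}. Shaping an equilibrium with external coils is standard in plasma physics (see \cite{CDG} for a mathematical treatment). What is new here is a way of making an arbitrary system of coils out of the fluid itself, with no force acting on it, and of coupling it to the given flow and to the outer layer.

\section{Axisymmetric Steady Flows}\label{axi}

In cylindrical coordinates we consider velocities
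\begin{equation}\label{ansatz}
u=\frac{\pa_z\psi}{r}\,e_r-\frac{\pa_r\psi}{r}\,e_z+\frac{F(\psi)}{r}\,e_\phi,\qquad \psi=\psi(r,z).
\end{equation}
They are divergence free, with vorticity $\omega=-F'(\psi)u+r^{-1}(\Delta^*\psi+FF'(\psi))e_\phi$, where $\Delta^*=\pa_r^2-r^{-1}\pa_r+\pa_z^2$. If $\psi$ solves the Grad-Shafranov equation
\begin{equation}\label{gs}
-\Delta^*\psi=FF'(\psi)+r^2P'(\psi),
\end{equation}
then $\omega\times u=\na P(\psi)$, and \eqref{euler} holds with
\begin{equation}\label{press}
p=-P(\psi)-\tfrac12|u|^2 .
\end{equation}
This computation is local. Different profiles $F,P$ may therefore be used in different regions, provided that the functions $F(\psi)$, $P(\psi)$ match. Conversely, every smooth axisymmetric steady flow has this form near a point of $\Pi$ where $(u_r,u_z)\ne0$, because $ru_\phi$ and $p+\frac12|u|^2$ are first integrals.

It is convenient to write \eqref{gs} in the variable $x=(r,z)$ as
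\begin{equation}\label{general}
L\psi:=-\na\cdot(\vr(r)\na\psi)=\vr(r)^{-1}\big(P'(\psi)+q(r)\Theta'(\psi)\big),
\end{equation}
where $\na$ is the planar gradient and
\begin{equation}\label{eulercase}
\vr=\frac1r,\qquad q=\frac1{r^2},\qquad \Theta=\frac{F^2}2 .
\end{equation}
Until its last step, the construction uses only that $\vr$ is positive and analytic, and that $q$ is smooth with $q'\neq0$.

\begin{rem}\label{exact}
Theorem \ref{main} is false with $\eps=0$. Take $F=P=0$ and $\psi_0=z/\sqrt{r^2+z^2}$, so that $u_0=x/|x|^3$ in $\Rr^3\setminus\{0\}$. Suppose that a smooth bounded solution $u$ of \eqref{euler} equals $u_0$ in a ball. The union of the trajectories of $u$ through the ball is open and connected. On it $\omega=0$, because $u\cdot\na\omega=\omega\cdot\na u$. Hence $u$ is harmonic there, and equals $u_0$ away from the origin by analytic continuation. But then the backward trajectories run into the origin with unbounded speed, a contradiction.
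\end{rem}

\begin{rem}\label{hole}
The disk $K$ cannot be replaced by an annulus. For a solution in $\Rr^3$, the flux $\oint(u_zu+pe_z)\cdot n$ through any closed surface is zero, and this passes to $C^1$ limits. Consider the irrotational flow around a circular vortex filament in the cross flow $\psi=\lambda z$. The flux through a torus enclosing the filament is the Kutta-Joukowski force, a nonconstant affine function of $\lambda$.
\end{rem}

The plan is the following. We place next to $K$ its mirror image in a horizontal plane, and enclose both in a layer across which the flow comes to rest. The flows in the two disks and in the layer do not fit together. We correct the mismatch by finitely many vortex rings, whose strengths are dictated by a Runge type theorem and may be very large. The difficulty is that each ring must itself be in equilibrium. For this reason we put all the rings in the mirror plane. There the vertical force vanishes by symmetry, whatever the strengths, and the radial force can be balanced by swirl in a thin core. Rings in this one plane suffice for the approximation, by uniqueness for the Cauchy problem.

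\section{Construction}\label{construct}

Let $K,\psi_0,F,P$ be as in Theorem \ref{main}. Let $T$ be a smooth, bounded, simply connected domain with closure in $\Pi$, which is symmetric about a horizontal line and contains $K$ strictly above that line. A large round disk will do. After a translation the line is $z=0$, and \emph{even} will mean even in $z$. We write $E^e$ for the union of a set $E$ with its mirror image, and $T_s$ for the open $s$-neighborhood of $T$.

Fix $\delta>0$ so small that the sets $T_s$, $0<s\le\delta$, are smooth and simply connected, with closure in $\Pi$. Put $Q=T_\delta$. We denote by $G$ the inverse of $L$ in $Q$ with zero Dirichlet data, and by $G(x,x')$ its kernel. Standard elliptic estimates (\cite{GT}) are used freely. In particular $G$ maps $L^2(Q)$ into $C(\overline Q)$, and $L^\infty(Q)$ into $W^{2,4}(Q)\subset C^{1,1/2}(\overline Q)$.

\step{The outer layer}
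Let $g_0$ be a continuous nondecreasing function on $\Rr$, smooth on $(0,\infty)$, with
\[
g_0(t)=0\ \ (t\le0),\qquad g_0(t)=t\log^3(1/t)\ \ (t>0\text{ small}),\qquad g_0(t)=1\ \ (t\ge1).
\]
We set $g=cg_0$, with a constant $c>0$. Since $g$ is nondecreasing, the equation
\begin{equation}\label{walleq}
L\psi+\vr^{-1}g(\psi)=0
\end{equation}
obeys the comparison principle. Its Dirichlet problem is solved by minimizing a strictly convex functional.

\begin{lemma}\label{wall}
There is $c>0$ with the following property. Let $0<s<\delta/4$, and let $\psi$ be a weak solution of \eqref{walleq} in $Q\setminus\overline{T_s}$, continuous up to the boundary, with $\psi=0$ on $\pa Q$ and $0\le\psi\le4$ on $\pa T_s$. Then $\psi$ is smooth in $Q\setminus\overline{T_s}$ and vanishes outside $T_{\delta/2}$.
\end{lemma}

\begin{proof}
By comparison, $0\le\psi\le4$. Let $d=\delta/8$ and $x_0\in\pa T_{\delta/2}$. The function $\bar\psi=4\exp(d^{-2}-|x-x_0|^{-2})$ vanishes at $x_0$ and equals $4$ on the circle $|x-x_0|=d$. Inside this circle,
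\[
|L\bar\psi|\le C|x-x_0|^{-6}\bar\psi\le C'\vr^{-1}g_0(\bar\psi),
\]
with constants independent of $x_0$. We take $c=C'$. Then $\bar\psi$ is a supersolution, so $\psi(x_0)=0$. By comparison again, $\psi=0$ outside $T_{\delta/2}$.

The function $\psi$ is $C^1$, and it is smooth where it is positive. For the zero set we follow \cite{EF}. For every $\alpha\in(0,1)$ and $i\ge0$ we have $|g^{(i)}(t)|\le Ct^{1-i-\alpha}$ on $(0,4]$. Let $x$ range over a compact subset of the domain, let $m=\psi(x)>0$ be small, and put $\rho=m^{\alpha/2}$. The positive function $\psi+m$ solves $(L+V)(\psi+m)=0$, where
\[
0\le V=\frac{g(\psi)}{\vr\,(\psi+m)}\le C\rho^{-2}.
\]
By Harnack's inequality, $v(y)=\psi(x+\rho y)/m$ is uniformly bounded on the unit disk. It solves a uniformly elliptic equation with the bounded nonlinearity $m^{\alpha-1}g(mv)$. Hence $v$ is uniformly Lipschitz near the origin, and $v\ge\frac12$ on a disk of fixed radius. For such values of $v$ the nonlinearity has uniformly bounded derivatives of every order, and Schauder estimates give $|\na^k\psi(x)|\le Cm^{1-k\alpha/2}$. Taking $\alpha<1/k$, we see that every derivative of $\psi$ tends to zero at the zero set. Therefore $\psi$ is smooth.
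\end{proof}

We fix this $c$. Let $\psi_*$ solve \eqref{walleq} in $Q\setminus\overline T$, with $\psi_*=3$ on $\pa T$ and $\psi_*=0$ on $\pa Q$. It is even and continuous up to the boundary, and $0\le\psi_*\le3$. Choose $s_0\in(0,\delta/4)$ so that $\psi_*>2$ on $\overline{T_{s_0}}\setminus T$, and put
\[
\Omega=T_{s_0},\qquad \Omega_1=T_{s_0/2},\qquad O=Q\setminus\overline\Omega .
\]
For $v\in C(\overline O)$, let $w=W[v]\in H^1_0(Q)$ be the unique solution of
\[
Lw+\vr^{-1}\one_O\,g(v+w)=0 .
\]
It is again given by convex minimization, and it is even if $v$ is. Since $g$ is bounded, $W[v]$ is bounded in $W^{2,4}(Q)$ independently of $v$. Moreover
\begin{equation}\label{lip}
\|W[v]-W[v']\|_{L^\infty(Q)}\le\|v-v'\|_{L^\infty(O)} .
\end{equation}
To see this, call the right side $m$, test the difference of the two equations with $(W[v]-W[v']-m)_+$, and use the monotonicity of $g$; then exchange $v$ and $v'$. Finally, by uniqueness,
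\begin{equation}\label{wstar}
w_*:=-G\big[\vr^{-1}\one_O\,g(\psi_*)\big]\qquad\text{satisfies}\qquad W[\psi_*-w_*]=w_* .
\end{equation}

\step{The profiles}
Choose a smooth disk $D\subset T\cap\{z>0\}$ which contains $K$ in its interior and near which $\psi_0$ solves \eqref{general}. Adding a constant to $\psi_0$ and translating the profiles, we may assume that $\psi_0>6$ on $D$. We modify the profiles outside a neighborhood of $\psi_0(D)$ so that $F$ (hence $\Theta$) and $P'+c$ are smooth on $\Rr$ and supported in an interval $(5,M)$. Adding a constant to $P$, we also arrange that
\begin{equation}\label{Pmatch}
P(t)=-\int_0^tg\qquad\text{for }1\le t\le5 .
\end{equation}
Equation \eqref{general} now reads
\begin{equation}\label{cavity}
L\psi=-c\vr^{-1}+f(r,\psi),\qquad f(r,t)=\vr^{-1}\big(P'(t)+c+q\,\Theta'(t)\big).
\end{equation}
The function $f$ vanishes unless $5<t<M$. On $\overline Q\times\Rr$ it is bounded, and Lipschitz in $t$ with some constant $\Lambda\ge1$.

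The next lemma, a Carleman estimate of classical type (\cite{Hor}), is the reason why no nondegeneracy of $\psi_0$ is needed.

\begin{lemma}\label{carl}
For $\tau$ large, there is a linear operator $R$ on $L^2(Q)$ such that $LRS=S$ in $Q$ and
\[
\|RS\|_\tau\le\frac1{4\Lambda}\|S\|_\tau,\qquad\text{where}\qquad\|S\|_\tau^2=\int_QS^2e^{2\tau z}\vr\,dx .
\]
\end{lemma}

\begin{proof}
The operator $L_0=\vr^{-1}L$ is symmetric in $L^2(\vr\,dx)$ and commutes with $\pa_z$. For $v\in C_0^\infty(Q)$,
\[
e^{-\tau z}L_0(e^{\tau z}v)=(L_0-\tau^2)v-2\tau\pa_zv,
\]
and the two terms on the right are orthogonal. By Poincar\'e's inequality, the norm of the left side is at least $C^{-1}\tau$ times the norm of $v$. By the Riesz representation theorem, the adjoint $e^{\tau z}L_0e^{-\tau z}$ has a linear right inverse of norm at most $C/\tau$. Undoing the conjugation gives $R$, with norm at most $C'/\tau$.
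\end{proof}

We fix $\tau$ and $R$. Now let $\eps_0>0$ be arbitrary; nothing chosen so far depends on it. We make three further choices, in this order.

\begin{enumerate}
\item A smooth disk $D'\subset T\cap\{z>0\}$, containing $D$ in its interior, in which $\psi_0$ solves \eqref{cavity}, and such that $\|f(r,\psi_0)\one_{D'\setminus D}\|_\tau\le\eps_0$.
\item A number $\eta\in(0,\frac16)$ with $6\eta\|\one_D\|_\tau\le\eps_0/(2\Lambda)$.
\item An even set $Y\subset\Omega_1\setminus(D^e\cup\{z=0\})$, which is a finite union of disjoint closed squares, such that the gap $Z=\Omega_1\setminus(D^e\cup Y)$ has very small area. Precisely, we require
\begin{equation}\label{gap}
\|G[\sigma\one_Z]\|_{L^\infty(Q)}\le\eta\qquad\text{whenever }|\sigma|\le\|f\|_\infty .
\end{equation}
\end{enumerate}

The set $Z$ is open and connected, and contains $I=\Omega_1\cap\{z=0\}$. We will control the solution on the complement
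\[
X=\overline Q\setminus Z=D^e\cup Y\cup(\overline Q\setminus\Omega_1).
\]
In $Z$ it may oscillate wildly, but by \eqref{gap} the nonlinearity there has little effect.

\step{Vortex filaments}
The unknown which stands for $f(r,\psi)\one_\Omega$ will range over the closed, bounded, convex set
\[
\cS=\Big\{\sigma\in L^2(Q):\ \sigma\text{ even},\ \ |\sigma|\le\|f\|_\infty,\ \ \sigma=0\text{ off }D^e\cup Z,\ \ \|(\sigma-f(r,\psi_0))\one_D\|_\tau\le\eps_0\Big\}.
\]
Let $\zeta(r)$ be a solution of the ordinary differential equation $L\zeta=-c\vr^{-1}$, with $\zeta\ge M+1$ on $\overline Q$. For $\sigma\in\cS$ we define an even target function in a neighborhood of $X$ in $\overline Q$ by
\begin{equation}\label{target}
\psi^\sigma=
\begin{cases}
\psi_0+R\big[\sigma\one_D-f(r,\psi_0)\one_{D'}\big]&\text{near }D,\\
\zeta&\text{near }Y,\\
\psi_*&\text{near }\overline Q\setminus\Omega_1,
\end{cases}
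\end{equation}
and by reflection near the mirror image of $D$. We put
\begin{equation}\label{hsigma}
h^\sigma=\psi^\sigma-G\big[-c\vr^{-1}\one_\Omega+\sigma\one_{D^e}\big]-w_* .
\end{equation}
Then $h^\sigma$ is even, vanishes on $\pa Q$, and satisfies $Lh^\sigma=0$ near $X$. Indeed, $L\psi^\sigma=-c\vr^{-1}+\sigma\one_{D^e}$ near $D^e\cup Y$. On the remaining piece we use \eqref{walleq}, \eqref{wstar} and the fact that $g(\psi_*)=c$ in $\Omega\setminus T$. By $H^2$ estimates (interior ones for $R$), the map $\sigma\mapsto h^\sigma$ is continuous from $\cS$ to $C(X)$ and has relatively compact range.

\begin{lemma}\label{runge}
There are distinct points $x_j=(r_j,0)\in I$, $1\le j\le n$, and bounded continuous functions $\Gamma_j:\cS\to\Rr$ with $|\Gamma_j|\ge1$, such that for all $\sigma\in\cS$
\begin{equation}\label{approx}
\Big\|\sum_j\Gamma_j(\sigma)G(\cdot,x_j)-h^\sigma\Big\|_{C(X)}\le\eta .
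\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal V\subset C(X)$ be the span of the even functions $G(\cdot,x')$, $x'\in I$. We first show that $h^\sigma\in\overline{\mathcal V}$. By the Hahn-Banach theorem, it suffices to prove that every even signed measure $\nu$ on $X$ which annihilates $\mathcal V$ also annihilates $h^\sigma$. The potential
\[
v(x')=\int_XG(x,x')\,d\nu(x)
\]
solves $Lv=0$ in $Z$, so it is analytic there. It vanishes on $I$. It is even, so $\pa_zv$ vanishes on $I$ too. By the equation all derivatives of $v$ vanish on $I$, and hence $v=0$ in the connected set $Z$. Let $\chi$ be a smooth cutoff equal to $1$ near $X$ and supported where $Lh^\sigma=0$. Then $\chi h^\sigma=Gm$, where $m=L(\chi h^\sigma)\in C_0^\infty(Z)$. Thus $\int h^\sigma d\nu=\int vm\,dx'=0$.

By compactness there are $k_1,\dots,k_N\in\mathcal V$ such that each $h^\sigma$ is at distance less than $\eta/2$ from one of them. Average the $k_i$ with weights proportional to $(\eta/2-\|h^\sigma-k_i\|_{C(X)})_+$. This gives \eqref{approx} with $\eta/2$ in place of $\eta$, and with bounded continuous coefficients.

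It remains to keep the coefficients away from zero. Let $M_0=1+\max_j\sup|\Gamma_j|$. For each $j$ we add $M_0\big(G(\cdot,x_j)-G(\cdot,x_j')\big)$, where $x'_j\in I$ is a new point. If the $x_j'$ are close enough to the $x_j$, the total change on $X$ is at most $\eta/2$.
\end{proof}

\step{The cores}
Each filament will be replaced by a small copy of a planar vortex. The radial solution of $-\Delta U=\Phi'(U)$ with $\Phi(t)=e^{-1/t}\one_{t>0}$ and $U(0)=1$ decreases strictly to $-\infty$. Rescaling $U$ and its argument, we obtain a profile $\Phi(t)=c_1e^{-c_2/t}\one_{t>0}$, with $c_1,c_2>0$, and a smooth radial function $U(y)$ such that
\[
-\Delta U=\Phi'(U),\qquad U=0\ \text{ on }|y|=1,\qquad\int\Phi'(U)\,dy=1 .
\]
Note that $\sqrt\Phi$ is smooth. Let $B=\{|y|\le2\}$ and
\[
\cN m(y)=\frac1{2\pi}\int_B\log\frac1{|y-y'|}\,m(y')\,dy' .
\]
Then $U=\cN\Phi'(U)$. Let $E$ be the space of functions in $C^1(B)$ which are even in $y_2$ and vanish at the origin, and let $E_0=\{\vp\in E:\pa_1\vp(0)=0\}$. We write $\langle v\rangle=v-v(0)$, and define $\cA:E_0\times\Rr\to E$ by
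\[
\cA(\vp,b)=\big\langle\vp-\cN\big(\Phi''(U)\vp+by_1\Phi'(U)\big)\big\rangle .
\]

\begin{lemma}\label{core}
The operator $\cA$ is invertible. The second component of $\cA^{-1}y_1$ is $b_*=-1/\int\Phi(U)\,dy<0$.
\end{lemma}

\begin{proof}
The function $\pa_1[\Phi'(U)]=\Phi''(U)\pa_1U$ has mean zero, and its potential is $\pa_1U$. By the symmetry of $\cN$,
\begin{equation}\label{pair}
\int_B\cA(\vp,b)\,\pa_1[\Phi'(U)]\,dy=-b\int y_1\Phi'(U)\pa_1U\,dy=b\int\Phi(U)\,dy .
\end{equation}
Since $\int y_1\pa_1[\Phi'(U)]\,dy=-1$, the second claim follows from the first.

The operator $\cA$ is a compact perturbation of the isomorphism $(\vp,b)\mapsto\vp+by_1$, so it is enough to prove that it is injective. Let $\cA(\vp,b)=0$. Then $b=0$ by \eqref{pair}. The formula $\vp=\cN(\Phi''(U)\vp)+\text{const}$ extends $\vp$ to a smooth solution of $-\Delta\vp=\Phi''(U)\vp$ in $\Rr^2$. In polar coordinates write $\vp=\sum_{l\ge0}\vp_l(s)\cos l\vartheta$. Each $\vp_l$ is a solution of a second order ODE which is regular at $s=0$, and is therefore determined by its coefficient of $s^l$. Since $\vp(0)=\pa_1\vp(0)=0$, we get $\vp_0=\vp_1=0$.

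For $l\ge2$ we have $\vp_l=O(s^l)$ at zero and $\vp_l=O(s^{-l})$ at infinity. The function $U_1=-U'(s)$ is positive and solves the equation of the mode $l=1$. It is comparable to $s$ at zero and to $1/s$ at infinity. Hence $v=\vp_l/U_1$ tends to zero at both ends, and
\[
(sU_1^2v')'=(l^2-1)s^{-1}U_1^2v .
\]
So $v$ has no positive maximum and no negative minimum, and $v=0$.
\end{proof}

Let $\vr_j,q_j,q_j'$ be the values of $\vr,q,q'$ at $r_j$, and put
\[
\gamma_j=-\frac{\vr'(r_j)}{2\vr_j},\qquad C_0=1+\frac{\|\cA^{-1}y_1\|}{2\pi}\max_j|\gamma_j| .
\]
The core size $a>0$ is the last parameter to be chosen. We write $\ell=\log(1/a)$. The remaining unknowns are the pairs $(\vp_j,b_j)$, which range over the ball
\[
\mathcal B=\{(\vp,b)\in E_0\times\Rr:\ \|(\vp,b)\|:=\|\vp\|_{C^1}+|b|\le C_0a\ell\}.
\]
Below, all error terms are uniform over $\cS\times\mathcal B^n$ as $a\to0$. For small $a$ the disks $B_j=x_j+aB$ are disjoint and lie in $Z$, and $U+\vp_j<0$ for $\frac32\le|y|\le2$. For $x=x_j+ay\in B_j$ we define
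\begin{equation}\label{omegaj}
\omega_j(x)=\frac{\Gamma_j(\sigma)}{a^2}\,\frac{\vr_j}{\vr(r)}\left(1+b_j\frac{q(r)-q_j}{aq_j'}\right)\Phi'\big(U(y)+\vp_j(y)\big),
\end{equation}
and we set $\omega_j=0$ elsewhere. These functions are even and bounded in $L^1$, and $\int\omega_j=\Gamma_j+O(a\ell)$. Consequently, for small $a$,
\begin{equation}\label{far}
\sum_j\|G\omega_j-\Gamma_jG(\cdot,x_j)\|_{C(X)}\le\eta .
\end{equation}

\step{The fixed point}
To each element $(\sigma,(\vp_j,b_j)_j)$ of $\cS\times\mathcal B^n$ we associate the even functions
\[
\mu=-c\vr^{-1}\one_\Omega+\sigma+\sum_j\omega_j,\qquad\psi=G\mu+W[G\mu].
\]
Thus $\psi=0$ on $\pa Q$ and
\begin{equation}\label{psieq}
L\psi=\mu-\vr^{-1}\one_O\,g(\psi).
\end{equation}
We then define new unknowns by
\begin{equation}\label{map}
\widetilde\sigma=f(r,\psi)\one_\Omega,\qquad(\widetilde\vp_j,\widetilde b_j)=\cA^{-1}e_j,
\end{equation}
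where
\[
e_j=\Big\langle\frac{\vr_j}{\Gamma_j}\psi(x_j+a\,\cdot)-U-\cN\big(\Phi''(U)\vp_j+b_jy_1\Phi'(U)\big)\Big\rangle\in E .
\]
We claim that, for small $a$, this map sends $\cS\times\mathcal B^n$ into itself.

Consider first $\widetilde\sigma$. By \eqref{hsigma}, on $X$,
\[
G\mu+w_*-\psi^\sigma=G[\sigma\one_Z]+\sum_jG\omega_j-h^\sigma .
\]
By \eqref{gap}, \eqref{approx} and \eqref{far}, this is at most $3\eta$ in absolute value. Since $\psi^\sigma=\psi_*$ on $O$, \eqref{lip} and \eqref{wstar} give $|W[G\mu]-w_*|\le3\eta$ in $Q$. Therefore
\begin{equation}\label{close}
|\psi-\psi^\sigma|\le6\eta<1\qquad\text{on }X .
\end{equation}
It follows that $\psi>M$ on $Y$, and that
\begin{equation}\label{collar}
1<\psi<4\qquad\text{on }\overline\Omega\setminus\Omega_1 .
\end{equation}
So $\widetilde\sigma$ vanishes off $D^e\cup Z$. On $D$ we use \eqref{target}, \eqref{close}, Lemma \ref{carl} and the choices of $D'$ and $\eta$ to obtain
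\begin{equation}\label{onD}
\|(\psi-\psi_0)\one_D\|_\tau\le\frac{2\eps_0}{4\Lambda}+6\eta\|\one_D\|_\tau\le\frac{\eps_0}{\Lambda}.
\end{equation}
As $f$ is $\Lambda$-Lipschitz in $t$, we conclude that $\widetilde\sigma\in\cS$.

Next we expand $\psi$ in the cores. We have $L(\vr^{-1/2}v)=\vr^{1/2}(-\Delta+V)v$, with the smooth potential $V=\vr^{-1/2}\Delta\vr^{1/2}$. Hence
\[
G(x,x')=\big(\vr(r)\vr(r')\big)^{-1/2}\Big(\frac1{2\pi}\log\frac1{|x-x'|}+H(x,x')\Big).
\]
Here $H$ and $\Delta_xH$ are bounded in $L^4(Q)$ as functions of $x$, uniformly in $x'$. So $H$ and $\na_xH$ are bounded on compact subsets of $Q\times Q$. For $x=x_j+ay\in B_j$ this gives
\begin{equation}\label{self}
\frac{\vr_j}{\Gamma_j}G\omega_j(x)=\Big(\frac{\vr_j}{\vr(r)}\Big)^{1/2}\left(\frac{\ell}{2\pi}\int_Bm_j+\cN m_j(y)+\int_BH(x,x_j+ay')m_j(y')\,dy'\right),
\end{equation}
where
\begin{align*}
m_j(y)&=\Big(\frac{\vr_j}{\vr(r)}\Big)^{3/2}\left(1+b_j\frac{q(r)-q_j}{aq_j'}\right)\Phi'(U+\vp_j)\\
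&=\Phi'(U)+\Phi''(U)\vp_j+b_jy_1\Phi'(U)+O(a)\qquad\text{in }L^\infty(B).
\end{align*}
We used that the quadratic terms are $O(a^2\ell^2)$. In particular $\int m_j=1+O(a\ell)$. Also $(\vr_j/\vr(r))^{1/2}=1+a\gamma_jy_1+O(a^2)$ in $C^1(B)$. Modulo constants and up to errors $O(a)$ in $C^1(B)$, the three terms of \eqref{self} are therefore
\[
\frac{a\ell\gamma_j}{2\pi}y_1,\qquad U+\cN\big(\Phi''(U)\vp_j+b_jy_1\Phi'(U)\big),\qquad 0 .
\]
The rest of $\psi$, namely $\psi-G\omega_j$, is bounded in $C^1(B_j)$ independently of $a$. In the variable $y$ it is a bounded constant plus $O(a)$. Since $|\Gamma_j|\ge1$, we arrive at
\begin{equation}\label{ej}
e_j=\frac{a\ell\gamma_j}{2\pi}y_1+O(a)\ \text{ in }E,\qquad\quad\frac{\vr_j}{\Gamma_j}\psi=\frac\ell{2\pi}+O(1)\ \text{ on }B_j .
\end{equation}
Thus $\|\cA^{-1}e_j\|\le(C_0-1)a\ell+O(a)\le C_0a\ell$ for small $a$, and the claim is proved.

For fixed $a$, the source $\mu$ is bounded in $L^\infty$, and it depends continuously on the unknowns with values in $L^2$. Hence $\psi$ is bounded in $C^{1,1/2}(\overline Q)$. By \eqref{lip} it depends continuously on the unknowns in the uniform norm, and so also in $C^1$. Since $\cN$ is compact from $L^\infty(B)$ to $C^1(B)$, the map \eqref{map} is continuous and has relatively compact range. By Schauder's theorem it has a fixed point, and from now on $\psi$ is the corresponding function.

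At the fixed point $\sigma=f(r,\psi)\one_\Omega$. The identity $\cA(\vp_j,b_j)=e_j$ says that, for some constant $\kappa_j$,
\begin{equation}\label{incore}
\psi(x_j+ay)=\kappa_j+\frac{\Gamma_j}{\vr_j}\big(U(y)+\vp_j(y)\big),\qquad y\in B .
\end{equation}
By \eqref{ej} and Lemma \ref{core}, for small $a$ we also have
\begin{equation}\label{sign}
|\psi|>M\ \text{ on }B_j,\qquad\quad b_j=\frac{b_*\gamma_j}{2\pi}\,a\ell+O(a).
\end{equation}
We introduce the smooth core profiles
\begin{equation}\label{coreprof}
\Phi_j(t)=\frac{\Gamma_j^2}{a^2}\,\Phi\Big(\frac{\vr_j(t-\kappa_j)}{\Gamma_j}\Big),\qquad\Theta_j=\frac{b_j}{aq_j'}\Phi_j,\qquad P_j=\Phi_j-q_j\Theta_j .
\end{equation}
By \eqref{omegaj} and \eqref{incore}, $\omega_j=\vr^{-1}(P_j'(\psi)+q\Theta_j'(\psi))$ in $B_j$. Also $\Theta(\psi)=0$ in $B_j$, by \eqref{sign}. So \eqref{psieq} is an equation of the form \eqref{general} in each of three regions:
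\begin{equation}\label{regions}
\begin{array}{ll}
\text{in }\Omega\setminus\bigcup_j(x_j+\frac34aB),&\text{with the profiles }P,\ \Theta;\\[3pt]
\text{in }B_j,&\text{with the profiles }P+P_j,\ \Theta_j;\\[3pt]
\text{in }O,&\text{with the profiles }-\int_0^tg,\ 0 .
\end{array}
\end{equation}
The functions $P_j(\psi)$ and $\Theta_j(\psi)$ vanish for $\frac32\le|y|\le2$. By \eqref{Pmatch} and \eqref{collar}, the first and third pairs of profiles agree at the values taken by $\psi$ near $\pa\Omega$. Hence the three descriptions match. By elliptic regularity $\psi$ is smooth near $\overline\Omega$. By Lemma \ref{wall} and \eqref{collar}, it is smooth in $O$ and vanishes outside $T_{\delta/2}$. We extend it by zero.

The function $\psi$ is not constant on any open subset of $\Omega$. Otherwise, since $q'\ne0$, the derivatives of both local profiles would vanish at that constant value. Unique continuation would then make $\psi$ constant in some $B_j$, or in the whole first region of \eqref{regions}, which is connected. The former contradicts \eqref{incore}. The latter contradicts \eqref{collar} and \eqref{sign}.

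Finally, $v=\psi-\psi_0$ solves $Lv=f(r,\psi_0+v)-f(r,\psi_0)$ in the interior of $D$. The objects $D$, $f$, $\Lambda$ and $\tau$ do not depend on $\eps_0$. So \eqref{onD} and interior estimates give, for every $k$,
\begin{equation}\label{conv}
\|\psi-\psi_0\|_{C^k(K)}\to0\qquad\text{as }\eps_0\to0 .
\end{equation}
In particular, for small $\eps_0$ the values of $\psi$ on $K$ lie in the range where the profiles were not modified.

\step{The flow}
We now use \eqref{eulercase}. To recover a swirl from $\Theta_j$ we need $\Theta_j\ge0$. Here $\gamma_j=1/(2r_j)>0$, so $b_j<0$ for small $a$, by \eqref{sign}. Since also $q_j'<0$, \eqref{coreprof} shows that $\Theta_j$ is a positive multiple of $\Phi_j$. Thus $F_j=\sqrt{2\Theta_j}$ is smooth. In physical terms, the self-induced force on a thin ring is of order $\ell$ and dominates all the other forces. It points outward, so it can be balanced by the tension of a swirl.

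We define $u$ and $p$ by \eqref{ansatz} and \eqref{press}, using in the three regions \eqref{regions} the swirls $F$, $F_j$, $0$ and the plasma pressures listed there. The definitions match. The velocity is smooth and has compact support away from the axis, and the pressure is $C^1$ with compact support. Equation \eqref{euler} holds in each region; in $O$ there is no swirl, and the computation of Section \ref{axi} needs only a $C^1$ plasma pressure. Then $p$ is smooth, because $\na p=-u\cdot\na u$. After undoing the normalizations of $\psi_0$ and $P$, we have obtained the following result, which contains Theorem \ref{main}.

\begin{thm}\label{precise}
Let $\psi_0$ be a smooth solution of \eqref{gs}, with smooth $F$ and $P$, near a smooth disk $K\subset\Pi$. Let $T$ be a smooth, bounded, simply connected domain with closure in $\Pi$, symmetric about a horizontal line, which contains $K$ strictly above that line. For all $k\ge0$ and $\eps,\delta>0$ there is an axisymmetric solution of \eqref{euler}, with $u$ and $p$ smooth and compactly supported in $\Rr^3$, such that:
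\begin{enumerate}
\item in $\widehat K$ the velocity is given by \eqref{ansatz}, where $\psi$ solves \eqref{gs} with the same $F,P$, and $\|\psi-\psi_0\|_{C^k(K)}<\eps$;
\item $\widehat T\subset\operatorname{supp}u\subset\widehat{T_\delta}$.
\end{enumerate}
\end{thm}

Because the profiles are unchanged, the choice $P=0$, $F=-\lambda\psi$ gives compactly supported flows which satisfy $\omega=\lambda u$ exactly in $\widehat K$, for any given $\lambda\in\Rr$. This should be compared with the Liouville theorems of \cite{CC,Nad}. Nondegenerate critical points of $\psi_0$ in the interior of $K$, such as magnetic axes and X-points, persist. By (2), the support need not be thin or have a nearly circular cross section.

Moving the axis far away, we also reach flows with a translation symmetry.

\begin{thm}\label{planar}
Let $F,P$ be smooth, and let $\chi_0(x_1,x_3)$ be a smooth solution of $-\Delta\chi=FF'(\chi)+P'(\chi)$ near a smooth disk $K\subset\Rr^2$. For all $k\ge0$ and $A>0$, the steady flow
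\[
u_0=\pa_3\chi_0\,e_1+F(\chi_0)\,e_2-\pa_1\chi_0\,e_3
\]
is a limit in $C^k(\{(x_1,x_3)\in K,\ |x_2|\le A\})$ of solutions of \eqref{euler} in $(C_0^\infty(\Rr^3))^3$.
\end{thm}

\begin{proof}
We use cylindrical coordinates about the line $x_1=-\rho$, $x_2=0$, with $\rho$ large. The function $\psi(r,z)=\rho\chi(r-\rho,z)$ solves \eqref{gs} with the profiles $\rho F(t/\rho)$ and $P(t/\rho)$ if and only if
\begin{equation}\label{bent}
-\Delta\chi+\frac{\pa_1\chi}{\rho+x_1}=FF'(\chi)+\Big(1+\frac{x_1}\rho\Big)^2P'(\chi).
\end{equation}
Choose a slightly larger smooth disk $K'$, containing $K$ in its interior, on which zero is not a Dirichlet eigenvalue of $\Delta+(FF'+P')'(\chi_0)$. This is possible because the eigenvalues are strictly monotone along a nested family of disks. The implicit function theorem, with parameter $1/\rho$, gives solutions of \eqref{bent} in $K'$ which equal $\chi_0$ on $\pa K'$ and converge to $\chi_0$ in $C^{k+2,1/2}(K')$. They are smooth in the interior. The corresponding velocities \eqref{ansatz} converge to $u_0$ in $C^k$ on the given set. For large $\rho$ this set lies in the solid torus generated by a disk between $K$ and $K'$, to which Theorem \ref{main} applies.
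\end{proof}

Thus a uniform stream, the cellular flow $\chi_0=\sin x_1\sin x_3$ and the Kelvin-Stuart cat's eyes are all locally uniform limits of compactly supported steady flows in space.

\section{2D Boussinesq}\label{bous}

The steady inviscid Boussinesq system in $\Rr^2$, for a velocity $u$, a temperature $\theta$ and a pressure $p$, is
\begin{equation}\label{bouseq}
u\cdot\na u+\na p=\theta e_2,\qquad u\cdot\na\theta=0,\qquad\na\cdot u=0 .
\end{equation}
Let $u=\na^\perp\psi=(-\pa_2\psi,\pa_1\psi)$. Then $u\cdot\na u=\frac12\na|u|^2-\Delta\psi\,\na\psi$, so \eqref{bouseq} holds with
\begin{equation}\label{bousansatz}
\theta=\Theta(\psi),\qquad p=x_2\Theta(\psi)-P(\psi)-\tfrac12|u|^2,
\end{equation}
provided that
\begin{equation}\label{bousgs}
-\Delta\psi=P'(\psi)-x_2\Theta'(\psi).
\end{equation}
In Section 4 of \cite{CLV} (we refer to the version of March 2019), compactly supported solutions are sought by imposing $u\cdot\na p=0$ and cutting off with a function of $p$. This route cannot give a nonzero temperature.

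\begin{prop}\label{nogo}
Let $(u,\theta,p)$ be a smooth solution of \eqref{bouseq} with $u$ and $\theta$ compactly supported. If $u\cdot\na p=0$, then $\theta=0$.
\end{prop}

\begin{proof}
Write $u=\na^\perp\psi$ with $\psi$ compactly supported. A component of a nonzero regular level set of $\psi$ is a periodic trajectory $\xi(t)$, on which $\theta$ is constant. Near it $p$ is a function of $\psi$. So along the trajectory $\na p=\lambda\na\psi=-\lambda u^\perp$ with a constant $\lambda$, and
\[
\ddot\xi=\lambda\dot\xi^\perp+\theta e_2 .
\]
Integrating over a period gives $\theta=0$ on the trajectory. By Sard's theorem such trajectories are dense in $\{u\ne0\}$, so $\theta=0$ on the support of $u$. Off the support, $\na p=\theta e_2$ gives $\pa_1\theta=0$. Hence $\theta$ vanishes on every horizontal line.
\end{proof}

The local stream function constructed in \cite{CLV} vanishes along a curve rather than at an isolated point, which is why the cutoff does not produce compact support there.

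The construction of Section \ref{construct} does not meet this obstruction. Equation \eqref{bousgs} is \eqref{general} with
\[
r=x_2,\qquad z=x_1,\qquad\vr=1,\qquad q=-r,
\]
and with $\Pi$ replaced by $\Rr^2$. The mirror line is now vertical. In the choice of the profiles we modify $\Theta$ itself, so that it is supported in $(5,M)$. Everything up to and including \eqref{conv} then applies as written, with $\gamma_j=0$.

The last step is simpler than before, because no square root is taken and the sign of $b_j$ does not matter: the vertical force on each vortex is balanced by the buoyancy of its core. We put $u=\na^\perp\psi$, and define $\theta$ and $p$ by \eqref{bousansatz} with the profiles \eqref{regions}. These definitions match as before. The functions $u$ and $\theta$ are smooth and compactly supported, and $p$ is $C^1$, hence smooth by \eqref{bouseq}. This proves our last result.

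\begin{thm}\label{bousthm}
Let $\psi_0$ be a smooth solution of \eqref{bousgs}, with smooth $P$ and $\Theta$, near a smooth disk $K\subset\Rr^2$. For all $k\ge0$ and $\eps>0$ there is a solution of \eqref{bouseq} with $u,\theta,p$ smooth and compactly supported in $\Rr^2$, such that on $K$ we have $u=\na^\perp\psi$ and $\theta=\Theta(\psi)$, where $\psi$ solves \eqref{bousgs} and $\|\psi-\psi_0\|_{C^k(K)}<\eps$.
\end{thm}

For instance, take $\psi_0=x_1$, $P=0$ and $\Theta=1$. We obtain smooth, compactly supported steady states whose temperature equals $1$ on any prescribed disk.

\end{document}
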